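\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corr}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{{\normalfont(\roman{enumi})}}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Fp}{\mathbb F_p}
\newcommand{\Sp}{\mathbb S}
\newcommand{\C}{\mathcal C}
\newcommand{\D}{\mathcal D}
\newcommand{\E}{\mathcal E}
\newcommand{\G}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\sH}{\mathsf H}
\newcommand{\sN}{\mathsf N}
\newcommand{\sT}{\mathsf T}
\newcommand{\sG}{\mathsf G}
\newcommand{\sE}{\mathsf E}
\newcommand{\sX}{\mathsf X}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\ol}{\overline}
\newcommand{\hot}{\mathbin{\wh\otimes}}
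\newcommand{\can}{\operatorname{can}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\Fil}{\operatorname{Fil}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Fr}{\operatorname{Fr}}
\renewcommand{\phi}{\varphi}

\title{Weights and positivity for families\\ of non-commutative varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents

\section*{Introduction.}

Kaledin's Hochschild-Witt complex \cite{Ka1} extends the de Rham-Witt
complex to associative algebras. It points to a crystalline
cohomology for non-commutative varieties, that is, for smooth and
proper DG categories, and the foundations of such a theory are now in
place. Mao \cite{Ma1} identified Hochschild-Witt homology with $TR$.
The periodic theory $TP$ recovers crystalline cohomology of schemes
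\cite{BMS}, compares to periodic cyclic homology of a lifting
\cite{PV}, and satisfies finiteness and the K\"unneth formula
\cite{BM}, \cite{AMN}. So a smooth and proper category $\C$ over a
finite field has finite-dimensional cohomology spaces
$$
H^i_{cr}(\C)=TP_{-i}(\C)[1/p]
$$
equipped with a Frobenius.

What one wants from this cohomology is a theory of weights. Following
Kontsevich \cite{Ko}, Tabuada formulated a Weil conjecture for
$H^i_{cr}(\C)$ \cite{Ta1} and a Riemann hypothesis for $L$-functions
of categories over global fields \cite{Ta2}. The cases proved there
come from algebraic varieties, and the $L$-functions of \cite{Ta2}
are only defined for admissible subcategories of derived categories
of varieties. In characteristic $0$, the counterpart of weights is
the positivity that comes from a polarization. There one knows
Hodge-to-de Rham degeneration \cite{Ka2} and the local monodromy
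theorem \cite{PVV}, but no polarization is available.

In this paper we show that a large part of both theories holds for
{\em arbitrary} families of smooth and proper categories. The
difficulty lies at the boundary of the base, since DG categories have
no semistable reduction. Our main result, Theorem~\ref{main}, says
that the $F$-isocrystal formed by the spaces $H^i_{cr}$ in a family
is always {\em overconvergent}. For families of varieties this is a
form of Berthelot's conjecture, see \cite{EV}. Together with the
theorems of Lafforgue and Abe, it gives the following for any family
over a connected scheme of finite type over $\Fp$
(Theorem~\ref{weights} and Corollary~\ref{rh}).
\begin{itemize}
\item The $L$-function of the family is rational.
\item If one fiber satisfies the Weil conjecture, then all of them
  do, and over a curve, the $L$-function satisfies the Riemann
  hypothesis. In particular, the Weil conjecture holds for every
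  smooth and proper category deformation equivalent to a smooth
  projective variety.
\item Over a smooth base, the family has $\ell$-adic cohomology
  sheaves for all $\ell\neq p$. Over a curve, their geometric
  monodromy representations come from families of ordinary varieties.
\end{itemize}
By reduction modulo $p$, we then prove that the logarithmic Higgs
bundle of a family over a complex curve is semistable
(Theorem~\ref{semist}). This yields non-commutative versions of
Fujita-Kawamata semipositivity, of the theorem of the fixed part, and
of the Arakelov inequality (Corollary~\ref{pos}).

\medskip

The idea of the proof is as follows. Smoothness and properness mean
that a category has an evaluation and a coevaluation. We show that
the evaluation can be extended across the boundary. The class of the
coevaluation meets an obstruction in negative $K$-theory, but this
obstruction lives on a finite thickening of the boundary, and it
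becomes torsion once a large enough $p$-adic tube is removed. The
composition of the two is then a compact operator, and Fredholm
theory does the rest.

Several ideas are borrowed. That duality and the killing of
thickenings lead to overconvergent coefficients is the insight behind
the refined invariants of Efimov and Scholze, see \cite{Ef},
\cite{MW}. We do not use their formalism, but Lemma~\ref{K.le} is
modelled on it. The use of Frobenius to de-complete cyclic homology
appears in \cite{Ka2} and \cite{Ma2}. Lifting to the sphere spectrum
is taken from \cite{KKM}. The closest earlier work is \cite{PVV},
which constructs the inverse Cartier structure modulo $p$ on the
Gauss-Manin connection. The passage from such a structure to
semistability is the argument of \cite{OV} and \cite{LSZ}; what is
new in Theorem~\ref{semist} is the control of the singular fibers.

\medskip

Section~\ref{prel} contains three general lemmas. In
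Section~\ref{cons} we construct the $F$-isocrystal, and in
Section~\ref{over} we prove that it is overconvergent.
Sections~\ref{app1} and~\ref{app2} give the applications in
characteristic $p$ and $0$.

We should say what is not proved. We do not prove the Weil conjecture
for an individual category: Theorem~\ref{weights} reduces a whole
family to finitely many constants, but says nothing about the
constants. Nor do we construct a polarization in characteristic $0$.

\section{Preliminaries.}\label{prel}

\subsection{Generalities.}

Tensor products are derived, $\hot$ is the $p$-completed tensor
product, and $X/a$ is the cone of $a$ acting on $X$. A {\em category
over} an $E_\infty$-ring $R$ is a small idempotent-complete stable
$R$-linear $\infty$-category. For an ordinary ring $R$, this is a DG
category up to Morita equivalence. We do not distinguish an algebra
from its category of perfect modules.

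A category is smooth and proper if it is dualizable. It then comes
from a smooth and proper algebra $A$, and its dual is $A^o$. The
diagonal bimodule gives both the evaluation functor $A\otimes_RA^o\to
R$ and the coevaluation, an object $\Delta$ of $A\otimes_RA^o$. We use
the following facts due to To\"en \cite{To}; for ring spectra, see
\cite{Mat} and \cite[Section 3]{KKM}.
\begin{itemize}
\item A smooth and proper algebra is a compact object in the category
  of algebras, and a compact algebra is smooth.
\item A module over a smooth algebra that is perfect over $R$ is
  perfect.
\item A smooth and proper algebra over a filtered colimit of rings is
  defined over one of them.
\end{itemize}

\begin{defn}
Let $O$ be an $E_\infty$-ring, let $t\in\pi_0O$, and let $A$ be a
smooth and proper algebra over $O[1/t]$. A {\em model} of $A$
consists of $O$-algebras $P$, $P'$ with $P[1/t]\cong A$,
$P'[1/t]\cong A^o$, and a $P\otimes_OP'$-module $V$, perfect over
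$O$, such that $V[1/t]$ is the diagonal bimodule.
\end{defn}

The module $V$ defines a functor $P\otimes_OP'\to O$ that extends the
evaluation. No finiteness is required of $P$ and $P'$. Models are
stable under base change.

\begin{lemma}\label{model.le}
If $O$ is $\Fp[z_1,\dots,z_\nu]$ or $\Sp_{(p)}[z]$, then every smooth
and proper algebra $A$ over $O[1/t]$ has a model.
\end{lemma}

\begin{proof}
The group $K_0(O[1/t])$ is generated by the free module. By
Thomason's extension theorem, the $O[1/t]$-module $A$ is therefore
$V[1/t]$ for a perfect $O$-module $V$. The $O$-algebra
$$
G=A\times_{\End_O(V)[1/t]}\End_O(V)
$$
acts on $V$, and $G[1/t]=A$. Write $G$ as a filtered colimit of
compact algebras. Since $A$ is compact, for one of them, say $G_0$,
the map $G_0[1/t]\to A$ has a section. The $G_0$-module $V$ is
perfect, so $G_1=\End_{G_0}(V)$ satisfies
$G_1[1/t]=\End_{G_0[1/t]}(A)$. This algebra receives a map from
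$A^o=\End_A(A)$. Put
$$
P=A\times_{G_0[1/t]}G_0,\qquad P'=A^o\times_{G_1[1/t]}G_1,
$$
and restrict the action of $G_0\otimes_OG_1$ on $V$ to $P\otimes_OP'$.
\end{proof}

\subsection{Lifting classes.}

We write $K$ for non-connective $K$-theory.

\begin{lemma}\label{K.le}
Let $t$ be a non-zero-divisor in a commutative ring $O$, let $\D$ be
a category over $O$, and let $\delta\in K_0(\D[1/t])$. There exists
$m\geq1$ with the following property. Let $\sE$ be a functor from
categories over $O$ to modules over an $E_\infty$-ring $\Lambda$,
with $\sE(0)=0$ and with a natural map of spectra $\ch:K\to\sE$.
Assume that $a\in\pi_0\Lambda$ annihilates $\pi_{-1}\sE(\D')$ for all
categories $\D'$ over $O/t^m$. Then $a\ch(\delta)$ lies in the image
of $\pi_0\sE(\D)$.
\end{lemma}

\begin{proof}
By the Artin-Rees lemma, the category of perfect $\Z[\tau]$-complexes
supported at $\tau=0$ is the bounded derived category of finitely
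generated $\tau$-power torsion modules. It is thus the colimit of the
bounded derived categories $D^b(\Z[\tau]/\tau^m)$ of finitely
generated modules. Let $\tau$ act on $\D$ by $t$, and put
$\D_m=\D\otimes_{\Z[\tau]}D^b(\Z[\tau]/\tau^m)$. This is a category
over $O/t^m$, and the sequence $\varinjlim\D_m\to\D\to\D[1/t]$ is
exact.

Since $K$ is localizing and commutes with filtered colimits, $\delta$
lifts to the cone of $K(\D_m)\to K(\D)$ for some $m$. Then
$\ch(\delta)$ lifts to the cone of $\sE(\D_m)\to\sE(\D)$, and $a$
kills its boundary in $\pi_{-1}\sE(\D_m)$.
\end{proof}

\subsection{Compact operators.}

\begin{lemma}\label{fred.le}
Let $B\to B'$ be a map of $p$-complete $p$-torsion free commutative
rings such that $B'[1/p]$ is flat over $B[1/p]$. Let $X$ be a derived
$p$-complete complex of $B$-modules, let $X'=X\hot_BB'$, and let $f$
be an endomorphism of $X$ in the derived category. Assume that
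\begin{enumerate}
\item the composition $X\xrightarrow{f}X\to X/p^2$ factors through an
  $h$-projective complex whose terms are free of finite rank, and
\item $f$ acts on $\pi_iX'$ as multiplication by $p$.
\end{enumerate}
Then the image of $\pi_iX$ spans $\pi_iX'[1/p]$ over $B'[1/p]$.
\end{lemma}

\begin{proof}
Represent $X$ by the termwise completion of an $h$-projective complex
of free modules, and $f$ by a chain map. By (i), $f$ modulo $p^2$ is
homotopic to a map with finitely generated image in each degree. Lift
the homotopy and correct $f$ by it. We then have decompositions
$X_j=L_j\oplus Y_j$, with $L_j$ free of finite rank, such that the
component $X_j\to Y_j$ of $f$ is divisible by $p^2$. The component
$Y_j\to Y_j$ of $p-f$ is $p$ times an automorphism.

Let $Z$ be the cone of $p-f$ on $X[1/p]$. The copies of the $Y_j[1/p]$
in the source of $p-f$, together with their differentials, span a
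contractible subcomplex of $Z$. The quotient has terms $(L_j\oplus
L_{j-1})[1/p]$. The same construction applies to the cone $Z'$ of
$p-f$ on $X'[1/p]$, and the second quotient is the base change of the
first. By flatness, $\pi_{i+1}Z$ spans $\pi_{i+1}Z'$. By (ii), the
boundary map $\pi_{i+1}Z'\to\pi_iX'[1/p]$ is onto.
\end{proof}

\section{Constructions.}\label{cons}

\subsection{Relative homology.}

We have $\pi_*\Z^{hS^1}=\Z[v]$ with $v$ of degree $-2$. For any
complex $X$ of abelian groups with a circle action, $X^{hS^1}$ is
$v$-complete, $X^{hS^1}/v=X$, and $X^{tS^1}=X^{hS^1}[1/v]$. Moreover,
$(X^{tC_p})^{hS^1}$ is the $p$-completion of $X^{tS^1}$, since both
reduce to $X^{tC_p}$ modulo $p$. No boundedness is needed here, see
\cite[Lemma IV.4.12]{NS}.

By \cite[Section IV.4]{NS}, there is a map of cyclotomic
$E_\infty$-rings $\Z\to THH(\Fp)$, where $\Z$ has the trivial
structure, and
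$$
\pi_*THH(\Fp)^{hS^1}=\Z_p[\sigma,v]/(\sigma v-p),\qquad \phi(v)=pv.
$$

Let $Q$ be a commutative monoid. Give $\Sp[Q]$ the trivial circle
action and the Frobenius induced by the $p$-th power map of $Q$. Then
$THH(\Sp[Q])\to\Sp[Q]$ is a map of cyclotomic rings, functorially in
$Q$; see \cite[Lemma IV.3.1]{NS} and \cite[Section 11.1]{BMS}. Given
a multiplicative map from $Q$ to an $\Fp$-algebra $R$ and a category
$\C$ over $R$, put
$$
\sH(\C)=THH(\C)\otimes_{THH(\Sp[Q])}\Sp[Q],\qquad
\sN=\sH^{hS^1},\qquad \sT=(\sH^{tC_p})^{hS^1}.
$$
The functor $\sH$ is symmetric monoidal with values in
$\sH(R)$-modules. The functors $\sN$ and $\sT$ are lax symmetric
monoidal with values in $p$-complete $\Z[Q]$-modules, and there are
two monoidal maps $\can,\phi:\sN\to\sT$. If $\sH(\C)$ is bounded
below, then $\sT(\C)=\sN(\C)[1/v]$. Since $v$ divides $p$, we can
then define
$$
F=\phi\circ\can^{-1}:\pi_*\sT(\C)[1/p]\to\pi_*\sT(\C)[1/p].
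$$
If $\sH(\C)$ is connective, then $\can$ is bijective on $\pi_0$.

For $Q$ trivial and $R$ a finite field, we obtain the space
$H^i_{cr}(\C)$ with its Frobenius $F$. For a smooth projective variety
$Y$, it is built from the Tate twists $H^{i+2j}_{crys}(Y)(j)[1/p]$,
$j\in\Z$, by \cite{BMS}.

\subsection{Coefficients.}

A {\em frame} on an $\Fp$-algebra $R$ is an \'etale map $\Fp[z]\to R$,
where $z=(z_1,\dots,z_\nu)$. It lifts to an \'etale $\Z[z]$-algebra
$R_\Z$, and then to an \'etale $\Sp[z]$-algebra $R_\Sp$. We denote by
$\wh R$ the $p$-completion of $R_\Z$.

From now on $\sH$, $\sN$, $\sT$ refer to the monoid of monomials in
$z$, and $\sH^{(j)}$, $\sN^{(j)}$, $\sT^{(j)}$ refer to the product of
$j+1$ copies of this monoid. These functors are cosimplicial in $j$.
If $\C_\Sp$ is a category over $\Sp[z]$ with base changes $\C_\Z$ to
$\Z$ and $\C$ to $\Fp$, then the K\"unneth formula for $THH$ gives
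\begin{equation}\label{lift.eq}
\sH^{(j)}(\C)\cong THH(\Fp)\otimes_\Z HH(\C_\Z/\Z[z]^{\otimes(j+1)}).
\end{equation}
This isomorphism is equivariant, monoidal and cosimplicial.

Let $D_j=\prod_I\wh R\,\xi^I/I!$ be the completed divided power
envelope of the diagonal in the $(j+1)$-fold power of $\wh R$. Here
$\xi$ stands for the differences of the coordinates. Let $\Fil^m$ be
the part of order at least $m$ in $\xi$.

\begin{lemma}\label{coeff.le}
We have $\pi_*\sN(R)=\wh R[\sigma,v]/(\sigma v-p)$ and
$\pi_*\sT^{(j)}(R)=D_j[v^{\pm1}]$. On $\wh R$, the map $\phi$ is the
Frobenius lifting with $\phi(z_a)=z_a^p$. On $D_1$, it preserves
$\Fil^2$.
\end{lemma}

\begin{proof}
The first formula follows from \eqref{lift.eq}. The homotopy of
$X=HH(R_\Z/\Z[z]^{\otimes(j+1)})$ is a divided power algebra over
$R_\Z$ on generators of degree $2$, and $\pi_0X^{tS^1}$ is the
Hodge-completed derived de Rham complex, whose $p$-completion is
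$D_j$; compare \cite[Section 5]{BMS}. The map $X\to
THH(\Fp)\otimes_\Z X$ induces an isomorphism on $(-)^{tC_p}$. Indeed,
by the Postnikov filtration it suffices to check this for a flat
abelian group with the trivial action, where it follows from the
formula for $THH(\Fp)^{hS^1}$. This gives the second formula.

Modulo $p$, the map $\phi$ on $\wh R$ is the Tate-valued Frobenius
$R\to\pi_0R^{tC_p}=R$, which is the $p$-th power map \cite[Sections
IV.1, IV.2]{NS}. It sends $z_a$ to $z_a^p$ by construction. Since
$D_1$ is torsion free, $\phi(\xi^I/I!)=\phi(\xi)^I/I!$ lies in
$\Fil^{|I|}$. Elements of $\Fil^m$ are divisible by $v^m$ in
$\pi_*\sN^{(1)}(R)$, so $\phi(\Fil^m)\subset p^mD_1$. Hence
$\phi(\Fil^2)\subset\bigcap_m(\Fil^2+p^mD_1)=\Fil^2$.
\end{proof}

\subsection{The isocrystal.}\label{isoc.subs}

The next lemma is proved as in \cite{AMN}.

\begin{lemma}\label{perf.le}
On smooth and proper categories $\C$ over a framed algebra $R$, the
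functor $\sN$ is symmetric monoidal with values in perfect
$\sN(R)$-modules. As an equivariant module, $\sH(\C)$ lies in the
thick subcategory generated by $\sH(R)$. Both $\can$ and $\phi$ induce
isomorphisms $\sN(\C)\otimes_{\sN(R)}\sT(R)\cong\sT(\C)$, where the
tensor product is taken along the corresponding map.
\end{lemma}

\begin{proof}
The $\sH(R)$-module $\sH(\C)=\sN(\C)/v$ is dualizable, so its homotopy
is finitely generated over $R[\sigma]$. By $v$-completeness,
$\pi_*\sN(\C)$ is finitely generated over the regular ring
$\pi_*\sN(R)$, so $\sN(\C)$ is perfect. The equivariant isomorphism
$\sN(\C)\otimes_{\sN(R)}\sH(R)\cong\sH(\C)$ gives the second claim,
and this implies that $\sN$ and $\sT$ are monoidal. Finally, a
monoidal map between monoidal functors is invertible on dualizable
objects.
\end{proof}

Recall that a convergent $F$-isocrystal on $\Spec R$ is a finite
projective $\wh R[1/p]$-module $M$ with an integrable connection and a
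horizontal isomorphism $\phi^*M\cong M$ \cite[Section 2]{Ke1}.

\begin{prop}\label{isoc.prop}
The module $M^i(\C)=\pi_{-i}\sT(\C)[1/p]$ with the map $F$ is a
convergent $F$-isocrystal. Its fiber at a closed point $x$ is
$H^i_{cr}(\C_x)$. The evaluation induces a perfect pairing
$\langle-,-\rangle$ between $M^i(\C)$ and $M^{-i}(\C^o)$.
\end{prop}

\begin{proof}
Each of the $j+1$ maps $\sH\to\sH^{(j)}$ identifies $\sH^{(j)}(\C)$
with $\sH(\C)\otimes_{\sH(R)}\sH^{(j)}(R)$. Since $D_j$ is flat over
$\wh R$, Lemma~\ref{perf.le} shows that it also identifies
$\pi_*\sT^{(j)}(\C)$ with $\pi_*\sT(\C)\otimes_{\wh R}D_j$. Let
$\delta_0,\delta_1:\sT\to\sT^{(1)}$ be the two maps for $j=1$. Then
\begin{equation}\label{nabla.eq}
\delta_1\alpha=\delta_0\alpha+\sum_a\xi_a\,\delta_0(\nabla_a\alpha)
\mod\Fil^2
\end{equation}
defines a connection, and the case $j=2$ shows that it is integrable.
A finite $\wh R[1/p]$-module with a connection is projective. The map
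$F$ is horizontal because it commutes with $\delta_0$, $\delta_1$ and
preserves $\Fil^2$. By Lemma~\ref{perf.le}, its linearization is
bijective and the pairing is perfect.

Let $\kappa$ be the residue field at $x$, and let $Q$ be its
multiplicative monoid. The algebra $\Fp[Q]$ is \'etale, so
$THH(\Sp[Q])\to\Sp[Q]$ is a $p$-adic equivalence. Thus the functor
$\sH$ attached to $Q\to\kappa$ is $THH$. By functoriality in the monoid
and Lemma~\ref{perf.le}, we get
$\sT(\C)\otimes_{\sT(R)}TP(\kappa)\cong TP(\C_x)$, compatibly with
$F$. Since $M^*(\C)$ is projective, this computes the fiber.
\end{proof}

Every smooth scheme is covered by framed affine schemes. We will not
need to compare different frames in general, since overconvergence is
a local property and the fibers do not depend on the frame.

\section{Overconvergence.}\label{over}

\begin{theorem}\label{main}
For any smooth and proper category $\C$ over a framed $\Fp$-algebra
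$R$ and any integer $i$, the $F$-isocrystal $M^i(\C)$ on $\Spec R$ is
overconvergent.
\end{theorem}

Until Subsection~\ref{end.subs}, let $O=\Fp[z]$ and $R=O[1/t]$, where
$t\in\Z[z]$ is not divisible by $p$. We put $\Lambda=\sN(O)$, and we
fix a smooth and proper $R$-algebra $A$ and a model $(P,P',V)$ of it.

\subsection{De-completion.}

On arbitrary categories, $\sN$ satisfies the K\"unneth formula only
after $v$-adic completion, while we need it after $p$-adic completion.
For a category $\D$ over $O$, put
$$
\sG(\D)=\sN(\D)\hot_{\Lambda,\phi}\sT(O),\qquad
\wt\sN(\D)=\sN(\D)\times_{\sT(\D)}\sG(\D),
$$
where the maps to $\sT(\D)$ are $\can$ and the linearization of
$\phi$. The functor $\wt\sN$ is lax symmetric monoidal, and
$\wt\sN(O)=\Lambda$. The cyclotomic trace is a map $K\to\sN$ together
with a homotopy between its compositions with $\can$ and $\phi$. It
therefore lifts to a natural map $\ch:K\to\wt\sN$.

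\begin{lemma}\label{dec.le}
\begin{enumerate}
\item The functor $\wt\sN$ is symmetric monoidal with values in
  $p$-complete $\Lambda$-modules.
\item On smooth and proper categories over $R$, we have
  $\wt\sN\cong\sN$.
\item For any $m\geq1$, $t^{2pm}$ is divisible by $p$ in
  $\pi_0\wt\sN(O/t^m)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Since $v$ is invertible on $\sT$ and $\sG$, we have
$\wt\sN/v=\sN/v=\sH$. So $v$ is invertible on the cones of the
K\"unneth maps for $\sN$ and for $\wt\sN$. Then $\phi(v)=pv$ is
invertible on the base change of the first cone along $\phi$, so that
$\sG$ satisfies the K\"unneth formula modulo $p$. Finally,
$\sN[1/v]\to\sT$ is an isomorphism modulo $p$, hence so is
$\wt\sN[1/v]\to\sG$. Thus the second cone vanishes modulo $p$.

(ii) The ring $\sN(R)$ is the $p$-completion of $\Lambda[1/t]$, so
$\sG(R)=\sT(R)$. By Lemma~\ref{perf.le}, $\sG\to\sT$ is then an
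isomorphism on smooth and proper categories over $R$.

(iii) Evaluate all functors on $O/t^m$. The element $t^m$ vanishes in
$\pi_0\sH$, so it is divisible by $v$ in $\pi_*\sN$. Hence
$\phi(t)^m$, and therefore $t^{pm}$, is divisible by $p$ in $\pi_0\sG$
and in $\pi_0\sT$. Since $\sH(O/t^m)$ is connective,
$\pi_0\sN=\pi_0\sT$. So $t^{pm}$ vanishes in the three rings $\sN/p$,
$\sG/p$, $\sT/p$. By the Mayer-Vietoris sequence, its square vanishes
in $\wt\sN/p$.
\end{proof}

\subsection{Moderate classes.}

Let $\sX$ be one of the functors $\sN$, $\sT$, $\sT^{(1)}$. In the
last case, $t$ acts through $\delta_0$.

\begin{defn}\label{mod.def}
A class $\alpha\in\pi_*\sX(A)$ is {\em moderate} if there exists $e$
such that for all $n\geq1$, the image of $t^{en}\alpha$ in
$\pi_*(\sX(A)/p^n)$ comes from $\pi_*(\sX(P)/p^n)$. We use the same
term for $A^o$ and $R$, with $P$ replaced by $P'$ and $O$.
\end{defn}

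The moderate elements of $\wh R$ form the weak completion $R^\dagger$
of $\wh O[1/t]$ over $\wh O$. It is Noetherian \cite{Fu}, $p$ lies in
its Jacobson radical, and its completion is $\wh R$. Thus $\wh R$ is
faithfully flat over $R^\dagger$. The ring $R^\dagger[1/p]$ consists of
the functions that converge on a strict neighborhood of $\{|t|=1\}$ in
the unit polydisc.

\begin{lemma}\label{mod.le}
The maps $\can$, $\phi$, $\delta_0$, $\delta_1$ preserve moderate
classes. The pairing of moderate classes in $\pi_*\sX(A)$ and
$\pi_*\sX(A^o)$ is moderate.
\end{lemma}

\begin{proof}
Each of the four maps is natural, and it sends $t$ to an element $t'$
with $t^p\in(t',p)$ in the coefficient ring of the target evaluated on
$O$. For $\delta_1$, this holds because $t-t'$ has divided powers.
Hence $t^{p(e+1)n}\in(t'^{\,en},p^n)$, which proves the first claim.
The second holds because $\sX/p^n=\sX\otimes_\Z\Z/p^n$ is lax
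monoidal, and $V$ extends the evaluation to a functor
$P\otimes_OP'\to O$.
\end{proof}

\begin{prop}\label{span.prop}
For every $i$, moderate classes span $\pi_i\sN(A)[1/p]$ over
$\wh R[1/p]$. The same holds for $A^o$.
\end{prop}

\begin{proof}
Let $m$ be given by Lemma~\ref{K.le} for $\D=P\otimes_OP'$ and the
class of $\Delta$, and put $e=4pm$. Let $B$ be the $p$-completion of
$$
\wh O[u]/(t^eu-p)=\wh O[p/t^e].
$$
It has no $p$-torsion. The map $B[1/p]\to\wh R[1/p]$ is the
restriction to an affinoid subdomain, so it is flat.

Consider the functor $\sE=\wt\sN\hot_{\wh O}B$. By
Lemma~\ref{dec.le}, it is symmetric monoidal with values in
$p$-complete modules over $\Lambda_B=\sE(O)$. Since $B\hot_{\wh O}\wh
R=\wh R$, it agrees with $\sN$ on smooth and proper categories over
$R$. In particular,
$$
\sE(P)\hot_B\wh R\cong\sE(P\otimes_OR)\cong\sN(A).
$$
In the ring $\pi_0\sE(O/t^m)$ we have $t^{2pm}=py$ for some $y$, so
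$p=t^eu=p^2y^2u$. By completeness, $1-py^2u$ is invertible, so $p=0$ in
this ring. Hence Lemma~\ref{K.le} provides a class
$$
c\in\pi_0\sE(P\otimes_OP')=\pi_0\bigl(\sE(P)\hot_{\Lambda_B}\sE(P')\bigr)
$$
that lifts $p\ch(\Delta)$. Let $f$ be the composition
$$
\sE(P)\xrightarrow{\ c\otimes1\ }\sE(P)\hot\sE(P')\hot\sE(P)
\longrightarrow\sE(P),
$$
where the last two factors are paired by means of $V$. After base
change to $\wh R$, this is $p$ times the composition of the
coevaluation and the evaluation of $A$. So $f$ acts on $\sN(A)$ by
$p$.

Modulo $p^2$, the class $c$ lies in the uncompleted product
$(\sE(P)/p^2)\otimes_{\Lambda_B}\sE(P')$. It therefore comes from
$Y\otimes_{\Lambda_B}\sE(P')$ for a finite cell $\Lambda_B$-module $Y$
mapping to $\sE(P)/p^2$, and $f$ modulo $p^2$ factors through $Y$. As a
complex of $B$-modules, $\Lambda_B\cong\bigoplus_{j\in\Z}B[2j]$. So $Y$
is represented by an $h$-projective complex whose terms are free of
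finite rank. By Lemma~\ref{fred.le}, the image of $\pi_i\sE(P)$ spans
$\pi_i\sN(A)[1/p]$.

It remains to see that this image consists of moderate classes. Since
$u^n$ vanishes in $\wh R/p^n$, the map $B\to\wh R/p^n$, $b\mapsto
t^{en}b$, takes values in the submodule $\wh O/p^n$. Tensoring with
$\wt\sN(P)$ over $\wh O$, we see that $t^{en}$ times the map
$\sE(P)\to\sN(A)/p^n$ factors through $\sN(P)/p^n$. The argument for
$A^o$ is symmetric.
\end{proof}

\begin{corr}\label{dag.corr}
Let $M^\dagger\subset M=M^i(A)$ be the $R^\dagger[1/p]$-span of the
images under $\can$ of the moderate classes in $\pi_{-i}\sN(A)$.
\begin{enumerate}
\item The module $M^\dagger$ is finite projective, and
  $M^\dagger\otimes_{R^\dagger}\wh R=M$.
\item An element of $M$ lies in $M^\dagger$ if and only if its pairings
  with all moderate classes in $\pi_i\sN(A^o)$ lie in
  $R^\dagger[1/p]$.
\item The module $M^\dagger$ is stable under $\nabla$, and $F$ induces
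  an isomorphism $\phi^*M^\dagger\cong M^\dagger$.
\end{enumerate}
\end{corr}

\begin{proof}
Choose moderate classes $\beta_1,\dots,\beta_r\in\pi_i\sN(A^o)$ that
span $M^{-i}(A^o)$. They define an embedding $M\subset\wh R[1/p]^r$.
Let $L=M\cap R^\dagger[1/p]^r$. By Lemma~\ref{mod.le}, $M^\dagger\subset
L$. By flatness, the maps
$$
M^\dagger\otimes_{R^\dagger}\wh R\to L\otimes_{R^\dagger}\wh R\to M
$$
are injective, and their composition is onto by
Proposition~\ref{span.prop}. Faithful flatness now gives
$M^\dagger=L$, and with it (i) and (ii).

Let $\alpha\in\pi_{-i}\sN(A)$ and $\beta\in\pi_i\sN(A^o)$ be moderate;
we omit $\can$ from the notation. By Lemma~\ref{mod.le},
$\langle\phi\alpha,\beta\rangle$ lies in $R^\dagger$, and
$\langle\delta_1\alpha,\delta_0\beta\rangle\in D_1$ is moderate. So the
coefficient of $\xi_a$ in the latter lies in $R^\dagger$. By
\eqref{nabla.eq}, this coefficient is
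$\langle\nabla_a\alpha,\beta\rangle$. By (ii), $M^\dagger$ is stable
under $F$ and $\nabla$. The map $\phi^*M^\dagger\to M^\dagger$ is
bijective by faithful flatness.
\end{proof}

\subsection{End of the proof.}\label{end.subs}

We use the following facts about a smooth dense open subscheme $U$ of
a variety $Y$; see \cite[Sections 2, 5]{Ke1}. The last two are theorems
of Kedlaya \cite[II, Theorem 4.2.1; I, Proposition 5.3.7]{Ke2}.
\begin{enumerate}
\item $F$-isocrystals on $U$ overconvergent within $Y$ can be glued
  Zariski-locally on $Y$.
\item Their restriction to convergent $F$-isocrystals on $U$ is fully
  faithful.
\item A convergent $F$-isocrystal on a smooth variety is
  overconvergent if its restriction to a dense open subset is.
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{main}.]
Choose $t$, divisible by all the $z_a$, such that $R[1/t]$ is finite
over $R_0=\Fp[z][1/t]$. By (iii), we may replace $R$ with $R[1/t]$. Let
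$g:\Spec R\to U=\Spec R_0$ be the resulting finite \'etale map. The
category $\C$ is smooth and proper over $R_0$, and its isocrystal over
$R_0$ is $g_*M^i(\C)$ by construction. Since $M^i(\C)$ is a direct
summand of $g^*g_*M^i(\C)$, by (ii) we may assume that $R=R_0$.

Cover $(\mathbb P^1)^\nu$ by the affine spaces with coordinates
$z_1^{\pm1},\dots,z_\nu^{\pm1}$. In each of them, $U$ is a principal
open subset. All these frames give the same functors $\sH^{(j)}$ on
categories over $R$, namely those attached to the group of Laurent
monomials. By Lemma~\ref{model.le} and Corollary~\ref{dag.corr},
$M^i(\C)$ is overconvergent within each chart. By (i) and (ii), it is
overconvergent within $(\mathbb P^1)^\nu$.
\end{proof}

\section{Applications I.}\label{app1}

\subsection{Recollection.}

A {\em $q$-Weil number of weight $w$} is an algebraic number all of
whose complex conjugates have absolute value $q^{w/2}$. For a closed
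point $x$ of an $\Fp$-scheme of finite type, let $d(x)$ be its degree
over $\Fp$, and let $F_x=F^{d(x)}$ be the linear Frobenius on the
fiber of an $F$-isocrystal.

\begin{theorem}[\cite{La}, \cite{Ab}, \cite{AE}, \cite{Ke3}]\label{comp}
Let $S$ be smooth and connected over $\Fp$, and let $M$ be an
irreducible overconvergent $F$-isocrystal on $S$ with coefficients in
$\ol\Q_p$. After dividing $F$ by a suitable constant
$\lambda\in\ol\Q_p^\times$, all eigenvalues of all $F_x$ become Weil
numbers of weight $0$. For any $\ell\neq p$ and any isomorphism
$\ol\Q_p\cong\ol\Q_\ell$, there is then an irreducible lisse
$\ol\Q_\ell$-sheaf on $S$ with the same eigenvalues at all closed
points.
\end{theorem}

If $S$ is a curve, Lafforgue's construction also shows that this sheaf
is {\em of geometric origin}: over a dense open subset of
$S\otimes\ol{\mathbb F}_p$, its constituents occur in the cohomology of
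a smooth projective family (see also \cite{KP}). Overconvergence is
essential in Theorem~\ref{comp}. The statement fails for the unit root
part of $H^1$ of a non-isotrivial family of ordinary elliptic curves.

\subsection{Weights.}

We say that a smooth and proper category over $\mathbb F_q$ {\em
satisfies the Weil conjecture in degree $i$} if all eigenvalues of the
linear Frobenius on $H^i_{cr}$ are $q$-Weil numbers of weight $i$. By
the theorems of Deligne and Katz-Messing, this holds for smooth
projective varieties. For a smooth and proper category $\C$ over a
scheme $S$ of finite type over $\Fp$, put
$$
L^i(\C/S,T)=\prod_x\det\bigl(1-T^{d(x)}F_x\mid H^i_{cr}(\C_x)\bigr)^{-1},
$$
where $x$ runs over the closed points of $S$.

\begin{theorem}\label{weights}
Let $\C$ be a smooth and proper category over a connected scheme $S$
of finite type over $\Fp$, and let $i\in\Z$. There exist constants
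$\lambda_1,\dots,\lambda_r\in\ol\Q_p^\times$ such that the following
holds.
\begin{enumerate}
\item For every closed point $x$, the eigenvalues of $F_x$ on
  $H^i_{cr}(\C_x)$ are $\lambda_a^{d(x)}\omega_{a,x}$, $1\leq a\leq r$,
  where the $\omega_{a,x}$ are Weil numbers of weight $0$. In
  particular, if one closed fiber satisfies the Weil conjecture in
  degree $i$, then all of them do.
\item The series $L^i(\C/S,T)$ is a rational function. Each of its
  reciprocal zeros and poles is the product of some $\lambda_a$ and a
  $p$-Weil number of integer weight at most $2\dim S$.
\item Assume that $S$ is smooth. For any $\ell\neq p$ and any
  isomorphism $\ol\Q_p\cong\ol\Q_\ell$, there is a semisimple lisse
  Weil $\ol\Q_\ell$-sheaf on $S$ whose Frobenius eigenvalues at each
  $x$ are those of $H^i_{cr}(\C_x)$. If $S$ is a curve, this sheaf is
  of geometric origin.
\end{enumerate}
\end{theorem}

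\begin{proof}
The quotient $\Xi$ of $\ol\Q_p^\times$ by the group of Weil numbers of
weight $0$ is uniquely divisible. To a closed point $x$, attach the
multiset of classes $[\mu]/d(x)\in\Xi$, where $\mu$ runs over the
eigenvalues of $F_x$. It does not change when the residue field is
extended. By Proposition~\ref{isoc.prop}, Theorem~\ref{main}, and
Theorem~\ref{comp} applied to the irreducible constituents of
$M^i(\C)$, it is constant when $S$ is affine, framed and connected.
Hence it is constant for any family over a smooth connected curve. Any
two closed points of $S$ are joined by a chain of images of such
curves. This proves (i).

For (ii), stratify $S_{red}$ by framed connected affine schemes. On
each stratum, Theorems~\ref{main} and~\ref{comp} express the
$L$-function as a product of factors $L(\mathcal F,\lambda T)$. Here
$\mathcal F$ is a lisse sheaf pure of weight $0$, and $\lambda$ has the
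same class in $\Xi$ as one of the $\lambda_a$. Now apply Grothendieck's
trace formula and \cite[Corollaire 3.3.4]{De}.

For (iii), the same two theorems give a semisimple Weil sheaf on each
framed affine open subset of $S$. By the Chebotarev theorem, these
sheaves define one and the same representation of the Weil group of
the function field. It is unramified on each of the open subsets,
hence on $S$.
\end{proof}

\begin{corr}\label{rh}
Assume that $S$ is a curve, and that one closed fiber of $\C$ satisfies
the Weil conjecture in degree $i$. Then $L^i(\C/S,T)$ has algebraic
coefficients. For any embedding of them into $\mathbb C$, the product
$L^i(\C/S,p^{-s})$ converges for $\operatorname{Re}s>i/2+1$ and extends
meromorphically to $\mathbb C$. All its zeros in the strip
$i/2<\operatorname{Re}s<i/2+1$ lie on the line
$\operatorname{Re}s=(i+1)/2$.
\end{corr}

\begin{proof}
All the $\lambda_a$ are $p$-Weil numbers of weight $i$. Algebraicity
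and convergence follow from Theorem~\ref{weights}~(i). By (ii), every
zero has $\operatorname{Re}s\in\frac12\Z$.
\end{proof}

\section{Applications II.}\label{app2}

\subsection{Semistability.}

Let $X$ be a smooth projective connected complex curve, let
$\Sigma\subset X$ be a finite set, and let $\C$ be a smooth and proper
category over $U=X\setminus\Sigma$. By \cite{Ka2} and \cite{Mat}, the
sheaves $HH_j(\C/U)$ are vector bundles that commute with base change,
and the Hodge-to-de Rham spectral sequence degenerates. Thus
$\cH=HP_i(\C/U)$ is a vector bundle with a Hodge filtration
$$
\Fil^j\cH=v^jHC^-_{i+2j}(\C/U),\qquad \gr^j\cH=HH_{i+2j}(\C/U).
$$
It carries the Gauss-Manin connection $\nabla$, which satisfies
Griffiths transversality \cite{Ge}, \cite{PVV}. This connection is the
boundary map attached to the square-zero extension
$\tau_{\leq1}HH(U)\to\mathcal O_U$. Equivalently, it is given by
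\eqref{nabla.eq} for the two maps $HP(\C/U)\to HP(\C/U\times U)$.

By \cite[Theorem 3]{PVV}, $\nabla$ has regular singularities and
quasi-unipotent local monodromy. We assume that the local monodromy is
unipotent, which can always be achieved on a finite cover of $X$. Let
$\ol\cH$ be the extension of $\cH$ to $X$ with nilpotent residues, and
extend the $\Fil^j$ to subbundles of it. The connection induces a
Higgs field
$$
\theta:\E\to\E\otimes\Omega^1_X(\Sigma),\qquad \E=\gr\ol\cH.
$$
Since the residues are nilpotent, $\deg\E=0$.

\begin{theorem}\label{semist}
The Higgs bundle $(\E,\theta)$ is semistable: every $\theta$-stable
subsheaf of $\E$ has degree at most $0$.
\end{theorem}

\begin{corr}\label{pos}
Let $d$ be the largest integer with $HH_d(\C/U)\neq0$, and let
$\mathcal L$ be the corresponding summand of $\E$ for $i=d$.
\begin{enumerate}
\item The vector bundle $\mathcal L$ is nef.
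\item For any $i$, a global horizontal section of $\cH$ that lies in
  $\Fil^j$ at one point lies in $\Fil^j$ everywhere. In particular,
  $\theta=0$ if $U$ is $\mathbb A^1$ or $\mathbb P^1$.
\item If $\mathcal L$ has rank $1$ and $\deg\Omega^1_X(\Sigma)\geq0$,
  then $0\leq\deg\mathcal L\leq\frac d2\deg\Omega^1_X(\Sigma)$.
\end{enumerate}
\end{corr}

\begin{proof}
(i) A quotient of $\mathcal L$ is the quotient of $\E$ by a
$\theta$-stable subsheaf, so its degree is non-negative. The same holds
on any finite cover of $X$, since $\ol\cH$ and its filtration commute
with pullback.

(ii) The horizontal sections span a trivial subbundle
$\G\subset\ol\cH$. Give it the induced filtration. Then
$\gr\G\subset\E$ is $\theta$-stable of degree $0$, hence saturated. So
the induced filtration commutes with passing to the fibers. Moreover,
$\bigoplus_{a<j}\gr^a\G$ is $\theta$-stable, so $\deg\Fil^j\G\geq0$. A
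subbundle of non-negative degree in a trivial bundle is constant.

(iii) By duality, $HH_j=0$ for $j<-d$. So the $\theta$-stable subsheaf
generated by $\mathcal L$ is $\bigoplus_{a=0}^r\mathcal
L\otimes\Omega^1_X(\Sigma)^{-a}$ for some $r\leq d$. Its degree is at
most $0$.
\end{proof}

The Higgs field is the contraction with the Kodaira-Spencer class
\cite{Ge}. So (ii) implies that a family of smooth and proper
Calabi-Yau categories over $\mathbb A^1$ has zero Kodaira-Spencer
class.

\subsection{Algebraic classes.}

To prove Theorem~\ref{semist}, we must compare the overconvergent
structure of Section~\ref{over} with the algebraic structure on $\cH$.
We call a class {\em $v$-moderate} if it satisfies
Definition~\ref{mod.def} with $p^n$ replaced by $v^n$.

\begin{lemma}\label{alg.le}
Let $O=\Z_{(p)}[z]$, let $t\in O$ be non-zero, and let $A$ be a smooth
and proper algebra over $O[1/t]$ with a model $(P,P',V)$. Then every
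class $\alpha\in HC^-_i(A/O)$ is $v$-moderate.
\end{lemma}

\begin{proof}
All homology is taken relative to $O$. Let $m$ be given by
Lemma~\ref{K.le} for $P\otimes_OP'$ and $\Delta$. Put
$\Lambda=O^{hS^1}$ and $\Lambda'=\Lambda\otimes_\Z\Z[u]$, with $u$ of
degree $-2$, and let $B=\Lambda'/(v-t^mu)$. Then $\pi_*B=O[u]$.

Over either $\Lambda$ or $\Lambda'$, the module $B$ is the cone of a map
of free modules with generators in even degrees, injective on homotopy.
So maps from $B$ to a module with even homotopy are the same as linear
maps on homotopy. In particular, $v-t^mu$ is null on $B$, and $B$ has a
$\Lambda'$-linear multiplication that is unital up to homotopy. The map
$B\to B/u=O$ is multiplicative, since all cells of
$B\otimes_{\Lambda'}B$ except the unit have negative degree.

Let $\sE(\D)$ be the $u$-completion of $HC^-(\D)\otimes_\Lambda B$. It
has natural external products, and $\sE/u=HH$. If $t$ is invertible on
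$\D$, then $\sE(\D)=HC^-(\D)$. We have $t^m=vy$ for some $y\in
HC^-_2(O/t^m)$. For a category $\D'$ over $O/t^m$, this gives
$t^m(1-uy)=0$ on $\pi_*\sE(\D')$, so $t^m=0$ there by completeness. By
Lemma~\ref{K.le}, $t^m\ch(\Delta)$ lifts to $\sE(P\otimes_OP')$.

As in Proposition~\ref{span.prop}, this lifting defines a
$\Lambda'$-linear endomorphism $f$ of $\sE(P)$ compatible with
multiplication by $t^m$ on $\sE(A)$. Modulo $u$, it is the contraction
with a class in $HH(P)\otimes_OHH(P')$, so it factors through a perfect
complex of $O$-modules. Hence there is $n_0$ such that for all $k\geq
i+2n_0-1$, the map $f$ vanishes on $HH_k(P)$, and $HH_k(A)=0$.

Consider the triangles $HH[-2n]\to\sE/u^{n+1}\to\sE/u^n$. They show
that $\sE/u^n$ commutes with inverting $t$. So for some $b$, the image
of $t^b\alpha$ lifts to a class $\alpha_{n_0}\in\pi_i(\sE(P)/u^{n_0})$.
Given $\alpha_n\in\pi_i(\sE(P)/u^n)$ with $n\geq n_0$, the obstruction to
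extending it lies in $HH_{i+2n-1}(P)$. So $f(\alpha_n)$ extends to a
class $\alpha_{n+1}$. Over $A$, extensions are unique, because
$HH_{i+2n}(A)=0$. By induction, $\alpha_n$ lifts
$t^{b+m(n-n_0)}\alpha$.

Finally, sending $u^k$ to $t^{m(n-k)}v^k$ for $k<n$, and to $0$ for
$k\geq n$, defines a $\Lambda$-linear map $B\to\Lambda/v^n$ that factors
through $B/u^n$. It sends $\alpha_n$ to a class in $HC^-(P)/v^n$ that
lifts $t^{b+m(2n-n_0)}\alpha$.
\end{proof}

\subsection{Comparison.}

Suppose that Theorem~\ref{semist} fails. All the data, including a
$\theta$-stable subbundle of positive degree, are defined over a
finitely generated $\Q$-algebra. Specializing at a general closed
point, we may assume that they are defined over a number field, and we
regard $X$ as a curve over $\Q$.

Enlarging $\Sigma$ changes neither $\E$ nor its $\theta$-stable
subbundles. So we may assume that the bundles $HH_j(\C/U)$ are trivial,
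and that there is a finite map $z:X\to\mathbb P^1$ which makes $U$
finite \'etale over $\Spec\Q[z][1/t]$, with $t\in z\Z[z]$. Changing $i$
by an even number, we may assume that $\gr^j\cH=0$ unless $0\leq j\leq
h$.

Spread everything out over $\Z[1/N]$. Then $U=\Spec R$, and $R$ lifts
to an \'etale $\Sp[z]$-algebra $R_\Sp$. Since $R\otimes\Q$ is a filtered
colimit of localizations of $R_\Sp$, after enlarging $N$ the category
$\C$ comes from a smooth and proper $R_\Sp$-algebra $A_\Sp$. Enlarging
$N$ again, we may assume the following.
\begin{itemize}
\item The curve $X$ is smooth and $\Sigma$ is \'etale over $\Z[1/N]$,
  and $R$ is finite \'etale over $R_0=\Z[1/N][z][1/t]$.
\item The filtered bundle $\ol\cH$, its connection with nilpotent
  residues, and the destabilizing subbundle are defined over $\Z[1/N]$.
\item The $R$-module $HH_*(A_\Z/R)$ has a basis that lifts to classes
  $\epsilon_a\in HC^-_{d_a}(A_\Z/R)$.
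\end{itemize}
The last condition involves only finitely many obstructions, and they
vanish rationally. Fix an odd prime $p\geq h+2$ that divides neither
$N$ nor $t$, and localize at $p$. Let $A=A_\Sp\otimes\Fp$, and put
$$
\wt\cH=\sum_jp^{-j}\Fil^j\ol\cH\subset\ol\cH[1/p].
$$
This lattice is stable under $p\nabla$, and the reduction of
$(\wt\cH,p\nabla)$ modulo $p$ is the reduction of $(\E,\theta)$.

\begin{prop}\label{fl.prop}
There is a horizontal isomorphism $\cH\otimes_R\wh R\cong\pi_i\sT(A)$
with the following properties.
\begin{enumerate}
\item The map $F$ induces an isomorphism $\phi^*\wt\cH\cong\cH$ over
  $\wh R$.
\item The map $F$ preserves $\cH\otimes_{R_0}R_0^\dagger[1/p]$, where
  the weak completion $R_0^\dagger$ is formed in either of the two
  standard charts of $\mathbb P^1$.
\end{enumerate}
\end{prop}

\begin{proof}
By \eqref{lift.eq}, the $\sN(R/p)$-module $\sN(A)$ is free on the
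$\epsilon_a$. This gives the isomorphism. It is horizontal because
\eqref{lift.eq} is cosimplicial. A basis of $\cH$ is formed by the
$v^j\epsilon_a$ with $d_a=i+2j$, and the $p^{-j}v^j\epsilon_a$ form a
basis of $\wt\cH$. We have
$F(p^{-j}v^j\epsilon_a)=v^j\phi(\epsilon_a)$, and these elements form a
basis by Lemma~\ref{perf.le}. This proves (i).

For (ii), it suffices to treat the chart with coordinate $z$. Regard
$A_\Sp$ as a smooth and proper algebra over $\Sp_{(p)}[z][1/t]$. Choose a
model for it by Lemma~\ref{model.le}, and use the induced models of
$A_\Z$ and $A$. By Lemma~\ref{alg.le} and \eqref{lift.eq}, the image in
$\pi_k\sN(A)$ of any $\alpha\in HC^-_k(A_\Z)$ is $v$-moderate. A moderate
class $\beta\in\pi_{-k}\sN(A^o)$ is also $v$-moderate, since $v^n$ divides
$p^n$.

The functor $\sN/v^n$ is lax monoidal, because
$\Z^{hS^1}/v^n=C^*(\mathbb{CP}^{n-1})$, and we have
$\pi_0(\sN(R_0/p)/v^n)=\wh R_0/p^n$. Hence
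$\langle\alpha,\beta\rangle\in R_0^\dagger$, and $\alpha\in M^\dagger$ by
Corollary~\ref{dag.corr}~(ii). Multiplication by $v$ and by $\sigma=p/v$
preserves moderate classes, so $\cH\otimes_{R_0}R_0^\dagger[1/p]\subset
M^\dagger$. This is an equality by faithful flatness, and $M^\dagger$ is
stable under $F$.
\end{proof}

\subsection{End of the proof.}

Let $\psi$ be another Frobenius lifting on an open part of the
$p$-completion of $U$, with coordinate $w$. Write
$\psi(w)-\phi(w)=pg$. The Taylor formula
\begin{equation}\label{taylor.eq}
F_\psi(\alpha)=\sum_{k\geq0}\frac{g^k}{k!}F\bigl((p\nabla_w)^k\alpha\bigr)
\end{equation}
defines a horizontal $\psi$-semilinear map. We have
$(p\nabla_w)^k\wt\cH\subset p^{k-h}\wt\cH$, and $p^{k-h}/k!$ is divisible
by $p$ for $k>h$, since $p\geq h+2$. So $F_\psi$ maps $\wt\cH$ to $\cH$,
and modulo $p$ the linearizations satisfy
\begin{equation}\label{exp.eq}
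F_\psi=F\circ\sum_{k\leq h}\frac{g^k}{k!}\Fr^*\theta_w^k,
\end{equation}
where $\Fr$ is the absolute Frobenius. In particular,
$F_\psi:\psi^*\wt\cH\to\cH$ is an isomorphism.

\begin{lemma}\label{bound.le}
Let $x$ be a point of $\Sigma\otimes\Fp$, let $w$ be a local equation of
$\Sigma$ at $x$, and let $\psi(w)=w^p$. Then $F_\psi$ extends to an
isomorphism $\psi^*\wt\cH\cong\ol\cH$ near $x$.
\end{lemma}

\begin{proof}
Let $W[[w]]$ be the completed local ring at $x$, and let $\Gamma$ be the
$p$-completion of $W((w))$. Let $\Gamma^\dagger\subset\Gamma$ consist of
the series that converge on some annulus $\rho_0<|w|<1$. In a chart
containing $z(x)$, the polynomial that is inverted is a unit times a
power of $w$, so $R\otimes_{R_0}R_0^\dagger$ maps to $\Gamma^\dagger$.
Proposition~\ref{fl.prop}~(ii) for the unit category shows that
$\phi(w)\in\Gamma^\dagger$. For $A$, it shows that the matrix of $F$ in a
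basis of $\ol\cH$ has entries in the field $\Gamma^\dagger[1/p]$.

The same is true for $F_\psi$. Indeed, the matrix $G_k$ of $\nabla_w^k$
has entries in $w^{-k}W[[w]]$. On a circle $|w|=\rho$ with $\rho$ close
to $1$, we have
$$
|\phi(G_k)|\leq\rho^{-pk},\qquad |pg|\leq|p|^{3/4},\qquad
|k!|\geq|p|^{k/2},
$$
so \eqref{taylor.eq} converges there.

Thus $F_\psi$ is a horizontal section $\gamma=\sum_{n\in\Z}\gamma_nw^n$ of
$\mathcal V\otimes\Gamma^\dagger[1/p]$, where $\mathcal V$ is the
$W[[w]][1/p]$-module $\operatorname{Hom}(\psi^*\ol\cH,\ol\cH)$. We have
$|\gamma_{-n}|=O(\rho^n)$ for some $\rho<1$. We show that $\gamma$ has no
polar part by a version of Christol's transfer argument; compare
\cite[I, Section 3.6]{Ke2}.

Let $r$ be the rank of $\mathcal V$. The operator $\partial=w\nabla_w$
preserves $\mathcal V$ and is nilpotent modulo $w$. Therefore
$$
\Pi_l=\prod_{j=1}^l(1+\partial/j)^r=\binom{\partial+l}{l}^r
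$$
annihilates $w^{-l}\mathcal V/\mathcal V$, while $\Pi_l\gamma=\gamma$. The
module $\mathcal V\otimes\Gamma[1/p]$ has a Frobenius structure. By
Dwork's standard estimate, the norms of the operators
$\binom\partial k=w^k\nabla_w^k/k!$ on it, for the $p$-adic norm of
$\Gamma$, grow subexponentially in $k$. Since $\binom{\partial+l}l$ is an
integral combination of the $\binom\partial k$ with $k\leq l$, the norms
of the $\Pi_l$ also grow subexponentially. The polar part of $\gamma$
equals that of $\Pi_l\bigl(\sum_{n<-l}\gamma_nw^n\bigr)$, which tends to
$0$ as $l\to\infty$. So it vanishes.

The same argument applies to $F_\psi^{-1}$. In bases of $\psi^*\wt\cH$
and $\ol\cH$, both maps have entries in $\Gamma$, hence in $W[[w]]$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{semist}.]
Reduce everything modulo $p$. The degrees of subsheaves of $\E$ are
bounded above, so we can choose a $\theta$-stable subsheaf $\G$ of maximal
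degree. It is a subbundle, and by assumption $\deg\G>0$.

By Proposition~\ref{fl.prop} and Lemma~\ref{bound.le}, the curve
$X\otimes\Fp$ is covered by open sets on which we have isomorphisms
$\Fr^*\E\cong\ol\cH$. By \eqref{exp.eq}, on the overlaps they differ by
unipotent automorphisms that preserve $\Fr^*\G$. So the images of
$\Fr^*\G$ glue to a subbundle $\G'\subset\ol\cH$ with
$\det\G'\cong\Fr^*\det\G$.

On $U$, we have $\nabla_zF(\alpha)=z^{p-1}F(\theta_z\alpha)$ for
$\alpha\in\E$. Hence $\G'$ is stable under $\nabla$, and its associated
graded sheaf for the Hodge filtration is a $\theta$-stable subsheaf of
$\E$. This subsheaf has degree $p\deg\G>\deg\G$, a contradiction.
\end{proof}

\end{document}
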